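\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tH}{\widetilde{\mathcal{H}}}
\newcommand{\barPH}{\overline{\mathbb{P}\mathcal{H}}}
\newcommand{\GL}{GL_2^+(\mathbb{R})}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Computing the orbit closure of a translation surface}
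\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that takes any translation surface with algebraic periods and returns its $\GL$-orbit closure. It follows that one can decide whether such a surface is a lattice surface, whether its orbit is dense in a component of its stratum, and whether one algebraic point of a rational polygon with algebraic vertices illuminates another. The proof combines Dozier's method of studying an affine invariant manifold in finitely many semianalytic charts of the multi-scale compactification with Hodge-theoretic results of Filip and of Eskin-Filip-Wright.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{translation surface} $X$ is a closed surface built from finitely many triangles in $\R^2$ by gluing their sides in pairs by translations. It carries a holomorphic $1$-form $\omega$ whose zeros lie in the set $\Sigma$ of vertices. We label the points of $\Sigma$, and we allow \emph{marked points}, that is, vertices of cone angle $2\pi$. The surfaces with given genus and cone angles form a \emph{stratum} $\cH$, and $\GL$ acts on $\cH$ by moving the triangles.

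By the work of Eskin-Mirzakhani \cite{em} and Eskin-Mirzakhani-Mohammadi \cite{emm}, the closure $\M_X$ of the orbit of $X$ is locally cut out by real linear equations in the edge vectors. This closure governs counting and illumination problems on $X$, and hence for billiards in rational polygons. Those theorems do not say how to find the equations from the triangles. In this paper we show that they can always be found.

We say that $X$ has \emph{algebraic periods} if the coordinates of its edge vectors are real algebraic numbers. Such a surface is specified by a finite amount of data.

\begin{thm}[Computability]
\label{thm:main}
There is an algorithm that, given a translation surface $X$ with algebraic periods in any stratum, halts and returns the tangent space to $\M_X$ at $X$, together with a finite presentation of $\M_X$.
\end{thm}

A finite presentation is a finite list of triangulations, with linear equations and polynomial inequalities on their edge vectors, that describes every surface in $\M_X$. The definition is in Section \ref{sec:presentations}. We obtain no bound on the running time.

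\subsection{Previous work}

In genus two, orbit closures can be identified from McMullen's classification \cite{mcm07}. In general, the procedures that work with a given flat surface are one-sided. Schmith\"usen \cite{sch} computes the Veech groups of square-tiled surfaces. The algorithms of Bowman \cite{bow}, Mukamel \cite{muk} and Edwards-Sanderson-Schmidt \cite{ess} compute the Veech group when it is a lattice, but need not halt otherwise. The \texttt{flatsurf} software, used by Delecroix-R\"uth-Wright \cite{drw}, applies Wright's Cylinder Deformation Theorem \cite{wri15} to produce subspaces of the tangent space to $\M_X$. This gives lower bounds for $\M_X$.

Baldi-Urbanik \cite{bu} made the finiteness theorem of Eskin-Filip-Wright \cite{efw} effective. Their result concerns the maximal atypical orbit closures of a stratum, described by algebraic equations. Our problem starts from a given polygonal surface, and includes the infinite families of orbit closures. To our knowledge, no algorithm halting on all inputs was known for Theorem \ref{thm:main}, or even for the special case of recognizing lattice surfaces.

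Our main tool comes from Dozier \cite{doz}. In order to bound the measure of the set of surfaces with several short saddle connections, he covered a stratum by finitely many semianalytic sectors of the multi-scale compactification \cite{bcggm}. He then used Filip's algebraicity theorem to show that an orbit closure meets each sector in finitely many linear subspaces. We transfer this finiteness to Delaunay triangulations, where it becomes something a computer can check.

Exploring an invariant locus by flipping Delaunay triangulations is not a new idea. It appears in \cite{bow} for Teichm\"uller discs, and for $L^\infty$-Delaunay triangulations in the \texttt{veerer} software of Bell, Delecroix and Schleimer. Our lower bounds follow the principle, due to McMullen \cite{mcm03}, M\"oller \cite{mol} and Filip \cite{fil}, that orbit closures are detected by real multiplication and torsion.

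\subsection{Finite presentations}
\label{sec:presentations}

Fix the underlying topological pair $(S,\Sigma)$. Let $\tH$ be the space of translation structures on $(S,\Sigma)$ with the given cone angles, up to isotopy rel $\Sigma$. Then $\cH=\tH/\Mod$, where $\Mod$ is the group of mapping classes fixing each point of $\Sigma$. Put $E=H^1(S,\Sigma;\R)$, and let $p:E\to H^1(S;\R)$ be the natural map. A subscript $\C$ denotes complexification. The period map $\Phi:\tH\to E_\C$ is a local biholomorphism. We fix a lift of $X$ to $\tH$ and also call it $X$.

\begin{defn}
For a subspace $W\subset E$, a \emph{$W$-sheet} is a connected component of $\Phi^{-1}(W_\C)$. It is a closed, $\GL$-invariant submanifold of $\tH$. A subset $\M\subset\cH$ is an \emph{affine invariant manifold} if it is the image of a sheet whose $\Mod$-translates form a locally finite family. These translates are the \emph{sheets of $\M$}.
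\end{defn}

Let $\tau$ be an isotopy class of triangulations of $S$ with vertex set $\Sigma$. Let $O_\tau\subset\tH$ be the open set where $\tau$ is realized by saddle connections. We use $\Phi$ to identify $O_\tau$ with a subset of $E_\C$. It is a union of components of the set where all triangles are positively oriented, so it is semialgebraic. Let $D_\tau\subset O_\tau$ be the semialgebraic set where $\tau$ is \emph{Delaunay}: the two angles opposite any edge have sum at most $\pi$.

\begin{defn}
A \emph{piece} is a triple $(\tau,W,\Omega)$, where $\Omega$ is a connected component of $O_\tau\cap W_\C$ that meets $D_\tau$. It is a \emph{piece of} the $W$-sheet that contains $\Omega$.
\end{defn}

The group $\Mod$ acts on pieces. An orbit is recorded by the combinatorial type of $\tau$ together with the sets $W$ and $\Omega$, written in the coordinates given by the edges of $\tau$.

\begin{thm}[Finite presentation]
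\label{thm:finite}
The pieces of a sheet of an affine invariant manifold $\M$ lie in finitely many $\Mod$-orbits.
\end{thm}

The list of these orbits is the \emph{finite presentation} of $\M$. The set $\M$ is the union of the images of the corresponding sets $\Omega\cap D_\tau$.

\subsection{Applications of Theorem \ref{thm:main} (Computability)}

\begin{cor}
\label{cor:decide}
For surfaces $X,Y$ with algebraic periods, each of the following is decidable:
\begin{enumerate}[(i)]
\item whether the Veech group of $X$ is a lattice;
\item whether the orbit of $X$ is dense in a component of its stratum;
\item whether $Y\in\M_X$;
\item whether two given points of $\Sigma$ are joined by a saddle connection on $X$.
\end{enumerate}
The rank and the field of definition of $\M_X$ are computable.
\end{cor}

A point of a polygon \emph{illuminates} another if they are joined by a billiard trajectory that does not hit a corner. Leli\`evre-Monteil-Weiss \cite{lmw} proved that in a rational polygon each point fails to illuminate only finitely many others.

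\begin{cor}[Illumination]
\label{cor:illum}
Consider polygons whose angles are rational multiples of $\pi$ and whose vertices have algebraic coordinates. There is an algorithm that, given such a polygon and distinct interior points $x,y$ with algebraic coordinates, decides whether $x$ illuminates $y$.
\end{cor}

\subsection{Deduction of the corollaries from Theorem \ref{thm:main}}

\begin{proof}[Proof of Corollary \ref{cor:decide}]
The rank and the field of definition are read off from the tangent space $V$. By Smillie's theorem (see \cite{sw}), the Veech group is a lattice exactly when the orbit is closed, that is, when $\dim V=2$. The orbit is dense in a component exactly when $V=E$. For (iii), find a Delaunay triangulation of $Y$ and test whether its edge vectors lie in a listed piece.

For (iv), we claim that such a saddle connection exists if and only if some triangulation in the presentation has an edge joining the two points. Suppose there is such an edge. Having a saddle connection between the two points is an open and $\GL$-invariant condition (as in \cite{lmw}). It holds somewhere on $\M_X$, so it holds at $X$.

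Conversely, let $s$ be such a saddle connection, and rotate it to be horizontal. It is the middle line of a thin immersed open rectangle that misses $\Sigma$. After a large vertical stretch, this rectangle contains the open disc with diameter $s$. By Fact \ref{fact:del}(i) below, $s$ is then an edge of a Delaunay triangulation of a surface in the orbit of $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:illum}]
Unfold the polygon, and let $\Sigma$ consist of all preimages of the corners, of $x$ and of $y$. This surface has algebraic periods. A straight segment from a preimage of $x$ to a preimage of $y$ that avoids the corners contains a saddle connection of the same kind. So it suffices to apply Corollary \ref{cor:decide}(iv) to finitely many pairs.
\end{proof}

\subsection{Heuristic for Theorem \ref{thm:main}}

We approach $\M_X$ from both sides. From above, we guess a subspace $W$ and walk through the $W$-sheet containing $X$, flipping edges to keep the triangulation Delaunay. If only finitely many pieces appear, then we have found a closed invariant set containing $X$.

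From below, we use that the periods of $X$ can be Galois conjugated. The conjugate classes lie in conjugates of the tangent space, and these are preserved by the Hodge star of every surface in the orbit. Applying Hodge stars therefore produces new vectors. Their linear independence is an open condition, so it can be verified numerically.

Two things must be proved.
\begin{enumerate}
\item The walk has to stop when the guess is right. The sets $D_\tau$ are not compact, even modulo scaling, so this is a statement about $\M_X$ near infinity.
\item The lower bounds have to reach the true dimension for the given surface $X$, however special it is.
\end{enumerate}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

\begin{itemize}
\item Section \ref{sec:background} states the results on orbit closures and Delaunay triangulations that we use.
\item Section \ref{sec:ms} defines finitely many sectors in the multi-scale compactification.
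\item In Section \ref{sec:edges}, we show that Delaunay edges represent only finitely many homology classes over each sector.
\item In Section \ref{sec:intersect}, we combine this with Dozier's argument to prove Theorem \ref{thm:finite}.
\item Sections \ref{sec:upper} and \ref{sec:lower} give the procedures for upper and lower bounds.
\item Finally, in Section \ref{sec:proof}, we run the two procedures together.
\end{itemize}

\section{Orbit closures and Delaunay triangulations}
\label{sec:background}

\subsection{Affine invariant manifolds}

\begin{thm}[\cite{em,emm}]
Every orbit closure $\M_X$ is an affine invariant manifold, and $\GL$ acts ergodically on it with respect to the Lebesgue measure class.
\end{thm}

Let $\M$ be an affine invariant manifold, and let $\cN$ be one of its sheets, say a $V$-sheet. Put
$$U=p(V),\qquad R=V\cap\ker p.$$
For $Y\in\cN$, let $T(Y)\subset V$ be the plane spanned by the real and imaginary parts of $\Phi(Y)$. The group $\operatorname{Gal}(\overline\Q/\Q)$ acts on $H^1(S,\Sigma;\overline\Q)$ through the coefficients. We write $V^\sigma,U^\sigma,R^\sigma$ for the conjugates of $V,U,R$.

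For $Y\in\tH$, define $J_Y\in\End(E)$ as follows. Given $v\in E$, let $h$ be the harmonic $1$-form on $Y$ representing $p(v)$, and let $J_Yv$ be the relative class of ${*h}$. The operator $J_Y$ depends continuously on $Y$. It vanishes on $\ker p$ and induces the Hodge star on $H^1(S;\R)$.

\begin{thm}
\label{thm:structure}
With this notation:
\begin{enumerate}[(i)]
\item \emph{(\cite{fil})} $\M$ is an algebraic subvariety of $\cH$.
\item \emph{(\cite{wri14,aem,fil})} $V$ is defined over a totally real number field. If $K$ is the smallest such field, then $U^\sigma\cap U=0$ whenever $\sigma|_K\neq\mathrm{id}$. The space $U$ is symplectic, of dimension $2k$, where $k$ is the rank of $\M$.
\item \emph{(\cite{filss,fil})} For every $Y\in\cN$ and every $\sigma$, the space $U^\sigma$ is invariant under the Hodge star of $Y$. A holomorphic $1$-form on $Y$ whose absolute class lies in $U^\sigma_\C$ has relative class in $V^\sigma_\C$. Consequently $J_YV^\sigma\subset V^\sigma$.
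\end{enumerate}
\end{thm}

The first two assertions of (iii) are Filip's real multiplication and twisted torsion conditions.

Let $G_\sigma(Y)$ be the group of automorphisms of $V^\sigma$ that are the identity on $R^\sigma$ and induce a symplectic map of $U^\sigma$. When $\sigma|_K=\mathrm{id}$, we also require them to preserve $T(Y)$.

\begin{thm}[\cite{efw}]
\label{thm:efw}
The algebraic hull of the Kontsevich-Zorich cocycle on $V^\sigma$ is $G_\sigma(Y)$. In particular, the fiber at almost every $Y$ of a measurable $\GL$-invariant subbundle of $\End(V^\sigma)$ is normalized by $G_\sigma(Y)$.
\end{thm}

\begin{rmk}
These theorems are often stated without marked points, and they extend to marked points in the usual way. The case $|\Sigma|=1$ is either unmarked or a torus. If $|\Sigma|\ge2$, the mod $2$ homology cover of $S\setminus\Sigma$ is branched over all of $\Sigma$. Passing to it gives a finite, equivariant, locally linear map from a finite cover of $\cH$ to a stratum without marked points. Pullback respects rational classes and harmonic forms.
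\end{rmk}

\begin{lemma}[One sheet]
\label{lemma:one}
The point $X$ lies on exactly one sheet $\cN$ of $\M_X$. The points $\gamma gX$, with $g\in\GL$ and $\gamma\in\Mod$ preserving $\cN$, are dense in $\cN$.
\end{lemma}

\begin{proof}
Two distinct sheets of $\M_X$ meet in a set that is nowhere dense in each. So the points lying on two sheets project to a closed, invariant, proper subset of $\M_X$. This subset misses the orbit of $X$. The points $\gamma gX$ with $\gamma\in\Mod$ are dense in the preimage of $\M_X$, which agrees with $\cN$ near each point of a dense subset of $\cN$. If $\gamma gX\in\cN$, then $\gamma\cN=\cN$, since $\gamma gX$ lies on only one sheet.
\end{proof}

\subsection{Delaunay triangulations}

The following is standard; see \cite{ms,bs}.

\begin{fact}
\label{fact:del}
Every translation surface has a canonical decomposition into convex polygons inscribed in circles. Its Delaunay triangulations are the triangulations obtained by adding diagonals to these polygons. Moreover:
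\begin{enumerate}[(i)]
\item A saddle connection is an edge of some Delaunay triangulation exactly when it is a chord of an isometrically immersed open disc that misses $\Sigma$.
\item The angles opposite an edge have sum $\pi$ exactly when the edge is one of the added diagonals. Any two Delaunay triangulations of a surface are joined by flips of such diagonals.
\item A Delaunay triangulation can be found from any triangulation by repeatedly flipping edges that violate the angle condition.
\end{enumerate}
\end{fact}

\begin{lemma}[Local finiteness]
\label{lemma:locfin}
The sets $D_\tau$ form a locally finite family of closed subsets of $\tH$.
\end{lemma}

\begin{proof}
Let $Y\in\tH$. On a surface $Y'$ near $Y$, the polygons of $Y$ persist as convex polygons. Give each of them a planar Delaunay triangulation. At $Y$, the angle condition along the sides of the polygons is strict, however they are triangulated. So it is strict at $Y'$ as well. We have thus found a Delaunay triangulation of $Y'$, and by Fact \ref{fact:del}(ii) the sides of the polygons belong to every Delaunay triangulation of $Y'$. Hence every Delaunay triangulation of $Y'$ is one of the finitely many Delaunay triangulations of $Y$. This proves both assertions.
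\end{proof}

\section{Multi-scale compactification}
\label{sec:ms}

The projectivized stratum is an open subset of a compact complex orbifold $\barPH$, constructed by Bainbridge-Chen-Gendron-Grushevsky-M\"oller \cite{bcggm}. We need only the following description of its charts; see also \cite[Section 2.2]{doz}.

\subsection{Discs and necks}

Each point of $\barPH$ is the center of an orbifold chart $\Delta$. This is a polydisc with moduli parameters $s_i$ and smoothing parameters $t_j$ as coordinates. Its intersection with the projectivized stratum is $\Delta^\circ=\{\prod t_j\ne0\}$. It carries a family $\cX\to\Delta$ of stable pointed curves $X_z$. For $z\in\Delta^\circ$, the curve $X_z$ carries a differential $\omega_z$, and $(X_z,\omega_z)$ represents $z$.

After shrinking $\Delta$, we can cover $\cX$ by finitely many open sets of the following two kinds. In each set, $\lambda$ is a function of $z$ with no zeros on $\Delta^\circ$, and $f$ is a holomorphic function with $|f-1|\le 1/2$.
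\begin{enumerate}[(i)]
\item \emph{Discs} $\{|y|<3\}\times\Delta$, on which
$$\omega_z=\lambda(z)\,y^mf\,dy,\qquad m\ge0.$$
\item \emph{Necks} $\{(u,v,z):|u|,|v|<3,\ uv=F(z)\}$, where $0<|F|<1/2$ on $\Delta^\circ$. They contain no point of $\Sigma$, and on them
$$\omega_z=\lambda(z)\,u^\kappa f\,\frac{du}{u}.$$
At a horizontal node, $\kappa=0$ and $f=1$. At a vertical node, $\kappa\ge1$.
\end{enumerate}
Indeed, away from the nodes, $\omega_z$ divided by the scaling factor of its level extends holomorphically over $\Delta$, and vanishes only at the labeled points. At a vertical node, the plumbing fixture carries a multiple of $(u^\kappa+rF^\kappa)\,du/u$, with $r$ holomorphic on $\Delta$. So $f=1+rv^\kappa$ there. The bound on $f$ is arranged by shrinking the coordinate neighborhoods and rescaling the coordinates.

The \emph{radius} of a point of a disc is $|y|$, and that of a point of a neck is $\max(|u|,|v|)$. Since the central fiber is compact, we may assume that every point of $\cX$ has radius less than $1$ in some disc or neck.

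\subsection{Sectors}

Choose a smaller concentric polydisc $\Delta'$ with compact closure in $\Delta$. A \emph{sector} is a set
$$Q=\{z\in\Delta':\operatorname{Re}(\zeta_jt_j)>0\text{ for all }j\},\qquad \zeta_j\in\{\pm1,\pm i\}.$$
These are the charts of \cite[Section 3]{doz}, except that we do not need the period map to be injective on them. Each sector is open, convex, semianalytic and relatively compact in $\Delta$. By compactness of $\barPH$, there are finitely many sectors such that every surface in $\cH$ has the form $(X_z,c\,\omega_z)$, with $c\in\C^*$ and $z$ in one of them.

Let $\cX_Q$ be the family over $Q$, and let $\Sigma_Q\subset \cX_Q$ be the union of the labeled sections. Since $Q$ is contractible, inclusion gives isomorphisms
$$H_1(X_z,\Sigma;\Z)\cong H_1(\cX_Q,\Sigma_Q;\Z),\qquad z\in Q.$$
We use these to identify the homology and cohomology groups of all the fibers over $Q$. We will twice use that a relatively compact semianalytic set has finitely many connected components, each of them path connected \cite{bm}.

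\section{Delaunay edges over a sector}
\label{sec:edges}

Fix a sector $Q$. The constants in this section depend on $Q$, but not on $z\in Q$.

We define finitely many subsets of $\cX_Q$, called \emph{tiles}. Each disc gives one tile, its set of points over $Q$ of radius less than $5/2$. Each neck gives four tiles, by imposing in addition one of the conditions $\operatorname{Re}(\zeta u)>0$ with $\zeta\in\{\pm1,\pm i\}$. A tile is a bundle over $Q$ whose fiber is a disc or a half-annulus, so it is simply connected. It is also semianalytic and relatively compact in $\cX$.

Call a straight segment in $(X_z,\omega_z)$ \emph{minimizing} if its interior misses $\Sigma$ and its length is the distance in $X_z$ between its endpoints.

\begin{lemma}[Bounded itineraries]
\label{lemma:itin}
There is a constant $n$ such that, for every $z\in Q$, each minimizing segment in $X_z$ is homotopic rel endpoints to a concatenation of at most $n$ paths, each lying in a tile.
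\end{lemma}

\begin{proof}
We cut the segment into \emph{steps}. Choose a disc or neck in which the initial point has radius less than $1$. Follow the segment until its radius there reaches $2$ or the segment ends. Then repeat from the point reached.

We first bound the number of steps. A \emph{collar} is a set $\{1\le|w|\le2\}$ in $X_z$, where $w$ is one of the coordinates $y,u,v$. The formulas for $\omega_z$ show that on each collar
$$C^{-1}\Lambda\,|dw|\le|\omega_z|\le C\Lambda\,|dw|.$$
Here $C$ is a constant, $\Lambda=|\lambda(z)|$ if $w$ is $y$ or $u$, and $\Lambda=|\lambda(z)F(z)^\kappa|$ if $w=v$. Every step except the last contains a subsegment that lies in a collar and joins its two boundary circles. This subsegment has length at least $\Lambda/C$. The collar has diameter at most $10C\Lambda$ in $X_z$. Since the segment is minimizing, all its visits to the collar lie in a subsegment of length at most $10C\Lambda$. So each collar is crossed by at most $10C^2$ steps, and the number of steps is bounded.

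A step in a disc lies in a tile. For a step in a neck, let $\theta$ be a continuous choice of $\arg u$ along it. We claim that $\theta$ changes by at most $2\pi$.

\medskip\noindent\underline{Horizontal node.}
The neck is a flat cylinder, and the step is a shortest path in it. So $\theta$ changes by at most $\pi$.

\medskip\noindent\underline{Vertical node.}
The value of $\omega_z$ on the tangent vector of the segment has constant argument. Hence $\theta'$ is a positive multiple of
$$\sin(\theta_0-\kappa\theta-\arg f)$$
for some constant $\theta_0$, and $|\arg f|\le\pi/6$. Thus $\theta'>0$ whenever $\theta_0-\kappa\theta\in\pi/2+2\pi\Z$, and $\theta'<0$ whenever $\theta_0-\kappa\theta\in-\pi/2+2\pi\Z$. So $\theta$ cannot pass downward through a value of the first kind, or upward through a value of the second kind. The values of each kind are spaced $2\pi/\kappa$ apart, and the claim follows.

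\medskip
The step is therefore homotopic, within the neck, to a path along which $\theta$ is monotone and changes by at most $2\pi$. Such a path can be cut into a bounded number of paths lying in tiles.
\end{proof}

\begin{lemma}[Finitely many edge classes]
\label{lemma:edges}
Only finitely many classes in $H_1(\cX_Q,\Sigma_Q;\Z)$ are represented by edges of Delaunay triangulations of the surfaces $(X_z,\omega_z)$ with $z\in Q$.
\end{lemma}

\begin{proof}
By Fact \ref{fact:del}(i), such an edge is a chord of an immersed open disc that misses $\Sigma$. The radius of this disc is the distance from its center to $\Sigma$. So the radii to the two ends of the chord are minimizing, and the edge is homotopic to their concatenation. By Lemma \ref{lemma:itin} (Bounded itineraries), its class is represented by a concatenation of paths lying in tiles $B_1,\ldots,B_r$, with $r\le2n$.

Record the sequence of tiles, and the component of $B_j\cap B_{j+1}$ that contains the $j$th junction. Record also the components of $B_1\cap\Sigma_Q$ and $B_r\cap\Sigma_Q$ that contain the endpoints. All these intersections are semianalytic and relatively compact, so there are finitely many possible records.

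Suppose that two concatenations have the same record. Join corresponding junctions and endpoints by paths in the recorded components. This writes the difference of the two concatenations, modulo paths in $\Sigma_Q$, as a sum of loops lying in tiles. Tiles are simply connected, so the two classes agree.
\end{proof}

\section{Intersecting the sectors with $\M$}
\label{sec:intersect}

The next lemma is the argument of \cite[Section 4]{doz}, in the form that we need.

\begin{lemma}[Finitely many subspaces]
\label{lemma:subspaces}
Let $\M$ be an affine invariant manifold and $Q$ a sector. Only finitely many subspaces of $H^1(\cX_Q,\Sigma_Q;\R)$ occur as the subspace of a sheet of $\M$ through a surface $(X_z,\omega_z)$ with $z\in Q$.
\end{lemma}

\begin{proof}
Let $Z\subset\Delta^\circ$ be the set of $z$ with $(X_z,\omega_z)\in\M$. By Theorem \ref{thm:structure}(i), $Z$ is the intersection of $\Delta^\circ$ with a closed analytic subset of $\Delta$; see \cite[Corollary 4.2]{doz} and its proof. So its regular locus $Z^{\mathrm{reg}}$ is semianalytic in $\Delta$, and $Z^{\mathrm{reg}}\cap Q$ has finitely many components.

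Locally, $Z$ is a finite union of submanifolds of the same dimension, one for each sheet. Its regular points are those lying on just one sheet. The subspace of that sheet is locally constant on $Z^{\mathrm{reg}}\cap Q$, so it takes finitely many values. Since $Q$ is open, any sheet passing through a point over $Q$ also passes through a point over $Z^{\mathrm{reg}}\cap Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite} (Finite presentation)]
Let $(\tau,W,\Omega)$ be a piece of a sheet of $\M$, and choose $Y\in\Omega\cap D_\tau$. Then $Y$ is isomorphic to $(X_z,c\,\omega_z)$ for some $z$ in one of our finitely many sectors $Q$. Multiplication by $c$ preserves sheets and Delaunay triangulations.

Under this isomorphism, $W$ becomes one of finitely many subspaces, by Lemma \ref{lemma:subspaces} (Finitely many subspaces). The edges of $\tau$ become elements of a finite set of homology classes, by Lemma \ref{lemma:edges} (Finitely many edge classes). So there are finitely many possibilities for $W$ written in the coordinates given by the edges of $\tau$. There are finitely many combinatorial types of $\tau$, and each semialgebraic set $O_\tau\cap W_\C$ has finitely many components $\Omega$.
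\end{proof}

\section{Upper bounds}
\label{sec:upper}

From now on $X$ has algebraic periods. Write $\Phi(X)=a+ib$. A \emph{candidate} is a subspace $W\subset E$ that contains $a$ and $b$ and is defined over $\overline\Q\cap\R$. The candidates can be enumerated. For a candidate $W$, let $\cN_W$ be the $W$-sheet containing $X$, and let $\mathcal F_W$ be its image in $\cH$.

Call two pieces $(\tau,W,\Omega)$ and $(\tau',W,\Omega')$ \emph{adjacent} if $\tau$ and $\tau'$ differ by one flip and $\Omega\cap D_\tau$ meets $\Omega'\cap D_{\tau'}$. This condition has the same meaning in $\tH$ and in $E_\C$. Indeed, if a period vector makes the triangles of both $\tau$ and $\tau'$ positively oriented, then the flipped quadrilateral is convex, and the two gluings give the same surface.

\begin{lemma}[Connectivity]
\label{lemma:conn}
Any two pieces of $\cN_W$ are joined by a chain of adjacent pieces.
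\end{lemma}

\begin{proof}
For each class of the equivalence relation generated by adjacency, take the union of the sets $\Omega\cap D_\tau$ over its members. These unions cover $\cN_W$. By Lemma \ref{lemma:locfin} (Local finiteness), they form a locally finite family of closed sets. They are disjoint, because the Delaunay triangulations of a single surface are joined by flips through Delaunay triangulations. Since $\cN_W$ is connected, there is only one class.
\end{proof}

The \emph{exploration} of $W$ is the following procedure. Find a Delaunay triangulation of $X$, and begin a list with the corresponding piece of $\cN_W$ containing $X$. Whenever a listed piece is adjacent to a piece that is not $\Mod$-equivalent to a listed one, add that piece. Stop when there is nothing to add.

Each step is effective. One can compute the connected components of a semialgebraic set defined over $\overline\Q\cap\R$, and decide whether two such sets meet or are equal \cite{bpr}. Testing $\Mod$-equivalence requires checking finitely many isomorphisms of triangulations.

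\begin{prop}[Upper bound]
\label{prop:upper}
If the exploration of $W$ stops, then it has listed all $\Mod$-orbits of pieces of $\cN_W$, and $\M_X\subset\mathcal F_W$. If $W$ is the tangent space to $\M_X$ at $X$, then the exploration of $W$ stops.
\end{prop}

\begin{proof}
Adjacency is $\Mod$-invariant. So by Lemma \ref{lemma:conn} (Connectivity), the exploration stops exactly when the pieces of $\cN_W$ lie in finitely many orbits, and it then lists all of these orbits.

In that case, the preimage of $\mathcal F_W$ in $\tH$ is the union of the translates of finitely many sets $\Omega\cap D_\tau$. This is a locally finite union of closed sets, by Lemma \ref{lemma:locfin} and because each $\tau$ has finite stabilizer. So $\mathcal F_W$ is closed. It is invariant and contains $X$, hence it contains $\M_X$. The last assertion is Theorem \ref{thm:finite} (Finite presentation).
\end{proof}

\section{Lower bounds}
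\label{sec:lower}

Let $\cN$ be the sheet of $\M_X$ through $X$. We use the notation $V,U,R,K,k$ of Section \ref{sec:background} for it, and put $T=T(X)$.

For $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$, let $T^\sigma\subset E_\C$ be the complex span of $\sigma(a)$ and $\sigma(b)$. Only finitely many pairs $(\sigma(a),\sigma(b))$ occur, and they can be computed from $X$. Let $L_\sigma$ be the smallest complex subspace of $E_\C$ that contains $T^\sigma$ and is invariant under $J_{gX}$ for all $g\in\GL$. Put $L=\sum_\sigma L_\sigma$. By Theorem \ref{thm:structure}(iii),
\begin{equation}
\label{eq:contain}
L_\sigma\subset V^\sigma_\C .
\end{equation}

\begin{defn}
\label{defn:attained}
A candidate $W$ is \emph{attained} if at least one of the following holds.
\begin{enumerate}[(i)]
\item $\dim L_\sigma\ge\dim W$ for some $\sigma$.
\item $W$ is defined over $\Q$, $\dim L\ge\dim W$, and $2\dim p(L_\sigma)>\dim p(W)$ for some $\sigma$.
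\end{enumerate}
\end{defn}

The last inequality in (ii) will serve to certify that $K=\Q$. We show that being attained can be verified in finite time, and then that $V$ is attained.

\subsection{Computing the operators $J_Y$}

\begin{lemma}[Effective Hodge star]
\label{lemma:effective}
Given a surface $Y$ with algebraic periods and a rational $\epsilon>0$, one can compute the matrix of $J_Y$ in an integral basis of $E$ with error at most $\epsilon$.
\end{lemma}

\begin{proof}
Fix a triangulation of $Y$ by saddle connections, and a class in $H^1(S;\Q)$ with harmonic representative $h$. We must approximate $\int_e{*h}$ for each edge $e$.

We first approximate ${*h}$ in $L^2$, by the hypercircle method of Prager-Synge \cite{ps}. A rational $1$-cocycle on an iterated midpoint subdivision of the triangulation defines a closed $1$-form that is constant on each small triangle. Enumerate the pairs $(\alpha,\beta)$ of such forms with $\alpha$ cohomologous to $h$. For each pair, compute the algebraic number $\|{*\alpha}-\beta\|_{L^2}^2$ exactly. Write $\alpha=h+d\varphi$. The form ${*d\varphi}$ is orthogonal to all closed forms, so
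$$\|{*h}-\beta\|_{L^2}\le\|{*\alpha}-\beta\|_{L^2}.$$
Piecewise linear functions are dense in the Sobolev space $W^{1,2}(Y)$. Thus $\alpha$ can approach $h$ and $\beta$ can approach ${*h}$, and the right side takes arbitrarily small values. So we can find $\beta$ within any prescribed $L^2$ distance of ${*h}$.

Next choose a rational $\rho>0$ less than half of every altitude of every triangle. The $\rho$-discs about the points of $\Sigma$ are then disjoint unions of sectors of the triangles. Given a closed $L^2$ form $\eta$, take a primitive on the disc about the initial point of $e$, and continue it along $e$ to the disc about the final point. Let $I_e(\eta)$ be its average over the second disc minus its average over the first. The mean value property holds for discs centered at cone points, so $I_e({*h})=\int_e{*h}$.

The two discs and a neighborhood of $e$ can be covered by an explicit finite family of overlapping convex planar sets. On a convex planar set, the Poincar\'e inequality holds with the diameter as its constant. Comparing averages over consecutive sets gives $|I_e(\eta)|\le C\|\eta\|_{L^2}$ with a computable constant $C$. Finally, $I_e(\beta)$ is an integral of explicit piecewise linear functions over circular sectors, so it can be computed to any precision. It differs from $\int_e{*h}$ by at most $C\|{*h}-\beta\|_{L^2}$.
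\end{proof}

\begin{lemma}[Verification]
\label{lemma:verify}
There is a procedure that, given $X$ and a candidate $W$, stops if and only if $W$ is attained.
\end{lemma}

\begin{proof}
By continuity, $L_\sigma$ is spanned by the vectors
$$J_{g_1X}\cdots J_{g_rX}\,\sigma(a),\qquad J_{g_1X}\cdots J_{g_rX}\,\sigma(b),$$
with $r\ge0$ and $g_i\in GL_2^+(\Q)$. Each $g_iX$ has algebraic periods, so by Lemma \ref{lemma:effective} these vectors can be computed to any precision. A lower bound for $\dim L_\sigma$, $\dim p(L_\sigma)$ or $\dim L$ holds exactly when some minor formed from these vectors, or from their images under $p$, is nonzero. If a minor is nonzero, this is seen at some finite precision. Whether $W$ is defined over $\Q$ is decided by exact linear algebra.
\end{proof}

\subsection{The algebra generated along the orbit}

For $Y\in\cN$, let $\cA_\sigma(Y)\subset\End(V^\sigma)$ be the unital algebra generated by the restrictions of the operators $J_{gY}$, $g\in\GL$. Then $L_\sigma=\cA_\sigma(X)_\C\,T^\sigma$.

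Put $T_\sigma=T$ if $\sigma|_K=\mathrm{id}$, and $T_\sigma=0$ otherwise. Let $P_\sigma$ be the space of relative classes of harmonic forms on $X$ whose absolute classes lie in the symplectic complement of $p(T_\sigma)$ in $U^\sigma$. By Theorem \ref{thm:structure}(iii),
$$V^\sigma=T_\sigma\oplus P_\sigma\oplus R^\sigma .$$
The operator $J=J_X$ preserves this decomposition. It is zero on $R^\sigma$, and is a symplectic complex structure on each of the other summands. We extend maps defined on one summand by zero on the others.

\begin{lemma}[Large algebra]
\label{lemma:algebra}
The algebra $\cA_\sigma(X)$ contains $\End(T_\sigma)$ and $\Hom(P_\sigma,P_\sigma\oplus R^\sigma)$.
\end{lemma}

\begin{proof}
The family $\cA_\sigma(Y)$ is constant along $\GL$-orbits, and is equivariant under the stabilizer of $\cN$ in $\Mod$. Its dimension is lower semicontinuous. Let $\cN'\subset\cN$ be the set where the dimension is largest. This set is nonempty, open and invariant, and $\cA_\sigma$ is a continuous subbundle of $\End(V^\sigma)$ over it. It has full measure by ergodicity, and it contains $X$ by Lemma \ref{lemma:one} (One sheet).

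By Theorem \ref{thm:efw}, $G_\sigma(Y)$ normalizes $\cA_\sigma(Y)$ for almost every $Y\in\cN'$. Both vary continuously on $\cN'$, so this holds at $Y=X$. In particular, $\cA_\sigma(X)$ contains all conjugates of $J$ by $G_\sigma(X)$.

Suppose $P_\sigma\neq0$. The differences $AJA^{-1}-J$, for $A\in Sp(P_\sigma)$, span a nonzero conjugation-invariant subspace of the simple Lie algebra $\mathfrak{sp}(P_\sigma)$. So $\mathfrak{sp}(P_\sigma)\subset\cA_\sigma(X)$. This Lie algebra acts absolutely irreducibly, so it generates $\End(P_\sigma)$. The same argument gives $\End(T_\sigma)$.

For $\varphi\in\Hom(P_\sigma,R^\sigma)$, we have $1+\varphi\in G_\sigma(X)$ and $J\varphi=0$. Hence
$$(1+\varphi)J(1+\varphi)^{-1}-J=\varphi J$$
lies in $\cA_\sigma(X)$. Since $J$ is invertible on $P_\sigma$, these maps fill out $\Hom(P_\sigma,R^\sigma)$.
\end{proof}

\subsection{The case $K=\Q$}

When $K=\Q$, the space $P_\sigma$ does not depend on $\sigma$, and we call it $P$. Two further lemmas are needed in this case. The first is a version of the argument behind McMullen's eigenform loci \cite{mcm03}.

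\begin{lemma}[Conjugate planes]
\label{lemma:planes}
Suppose $K=\Q$ and $k\ge2$. Then for some $\sigma$, the plane $p(T^\sigma)$ is equal to neither $p(T)_\C$ nor $p(P)_\C$.
\end{lemma}

\begin{proof}
Suppose not. Let $\pi$ be the projection of $H^1(S;\R)$ onto $p(T)$ along its symplectic complement. Its entries in an integral basis lie in a number field. Each Galois conjugate $\pi^\sigma$ is the symplectic projection onto $p(T)$ or onto $p(P)$. Both subspaces are invariant under the Hodge star of every $gX$. So each $\pi^\sigma$ is an orthogonal projection for the Hodge inner product of every $gX$.

Let $B\subset\cN$ be a nonempty, relatively compact open set, and suppose $\gamma gX\in B$. The Galois conjugates of $\gamma\pi\gamma^{-1}$ are the matrices $\gamma\pi^\sigma\gamma^{-1}$. These are orthogonal projections for the Hodge inner product at a point of $B$, so their entries are bounded independently of $\gamma$ and $g$. Since $\gamma$ acts by an integer matrix, the entries of $\gamma\pi\gamma^{-1}$ lie in a fixed number field and have a fixed common denominator. So only finitely many matrices $\gamma\pi\gamma^{-1}$ occur, and hence only finitely many planes $\gamma\,p(T)$.

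Now $p\Phi(\gamma gX)\in\gamma\,p(T)_\C$, and the points $\gamma gX$ are dense in $B$ by Lemma \ref{lemma:one}. So the open subset $p\Phi(B)$ of $U_\C$ lies in finitely many planes. This forces $k=1$, a contradiction.
\end{proof}

\begin{lemma}[Torus covers]
\label{lemma:torus}
Suppose $K=\Q$ and $k=1$. Then $V_\C\subset\sum_\sigma T^\sigma$.
\end{lemma}

\begin{proof}
The space $\sum_\sigma T^\sigma$ is Galois invariant, so it is defined over $\Q$. Its annihilator is therefore spanned by classes $c\in H_1(S,\Sigma;\Z)$, and each of these has period zero on $X$. We must show that such a class $c$ annihilates $V$.

Since $U$ is a rational plane, the absolute periods of any $Y\in\cN$ form a lattice $\Lambda(Y)\subset\C$, which varies continuously with $Y$. Consider the condition that the period of $c$ lies in $\Lambda(Y)$. It depends only on the boundary of $c$, which $\Mod$ fixes. So it defines a closed, invariant subset of $\M_X$. This subset contains $X$, so the condition holds on all of $\cN$.

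By Baire's theorem, there is then a single class $\beta\in H_1(S;\Z)$ with the same period as $c$ on an open subset of $\cN$. Thus $c-\beta$ annihilates $V$. It follows that $\beta$ has period zero on $X$, so it annihilates $p(T)=U$. Hence $c$ annihilates $V$.
\end{proof}

\subsection{Proof that the tangent space is attained}

\begin{prop}[Lower bound]
\label{prop:lower}
The tangent space $V$ is an attained candidate.
\end{prop}

\begin{proof}
It is a candidate by Theorem \ref{thm:structure}(ii). Note that $p(T^\sigma)$ has dimension $2$ for every $\sigma$.

\medskip\noindent\underline{Case 1:} \emph{$K\neq\Q$.}
Choose $\sigma$ with $\sigma|_K\ne\mathrm{id}$. Then $T_\sigma=0$, so $T^\sigma$ contains a vector with nonzero component in $(P_\sigma)_\C$. Lemma \ref{lemma:algebra} (Large algebra) gives $L_\sigma=V^\sigma_\C$, and condition (i) of Definition \ref{defn:attained} holds.

\medskip\noindent\underline{Case 2:} \emph{$K=\Q$ and $k=1$.}
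Lemma \ref{lemma:torus} (Torus covers) gives $\dim L\ge\dim V$. Also $2\dim p(L_\sigma)\ge4>\dim U$ for every $\sigma$. So condition (ii) holds.

\medskip\noindent\underline{Case 3:} \emph{$K=\Q$ and $k\ge2$.}
Take $\sigma$ from Lemma \ref{lemma:planes} (Conjugate planes). Since $p(T^\sigma)\ne p(T)_\C$, some vector of $T^\sigma$ has nonzero component in $P_\C$. By Lemma \ref{lemma:algebra},
$$L_\sigma\supset(P\oplus R)_\C .$$
Since $L$ also contains $T_\C$, we get $\dim L\ge\dim V$.

If $k\ge3$, then $2\dim p(L_\sigma)\ge4k-4>2k$. If $k=2$, then $p(P)_\C$ is a plane different from $p(T^\sigma)$. So some vector of $T^\sigma$ has nonzero component in $T_\C$, and Lemma \ref{lemma:algebra} gives $p(L_\sigma)=U_\C$. In both cases condition (ii) holds.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

It remains to check that the upper and lower bounds can meet only at the right answer.

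\begin{proof}[Proof of Theorem \ref{thm:main} (Computability)]
Enumerate the candidates. For each candidate $W$, run both the exploration of $W$ and the procedure of Lemma \ref{lemma:verify} (Verification), interleaving all of these computations. Halt as soon as both have stopped for one $W$. Return $W$ and its list of pieces.

By Proposition \ref{prop:upper} (Upper bound) and Proposition \ref{prop:lower} (Lower bound), both procedures stop for $W=V$. So the algorithm halts.

Let $W$ be the candidate it returns. By Proposition \ref{prop:upper}, $\M_X\subset\mathcal F_W$, so the sheet $\cN$ is covered by the countably many closed sets $\gamma\cN_W$, $\gamma\in\Mod$. By Baire's theorem, one of them contains an open subset of $\cN$. For this $\gamma$ we have $V\subset\gamma W$, and then $\cN\subset\gamma\cN_W$ by connectedness.

We claim that $\dim V\ge\dim W$. If $W$ satisfies condition (i) of Definition \ref{defn:attained}, this follows from \eqref{eq:contain}. Suppose that it satisfies condition (ii). Then $\gamma W$ is defined over $\Q$, so it contains every conjugate of $V$. If $K\neq\Q$, then by Theorem \ref{thm:structure}(ii) the space $p(\gamma W)$ contains two conjugates of $U$ with zero intersection. By \eqref{eq:contain}, this would give
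$$\dim p(W)\ge2\dim U\ge2\dim p(L_\sigma)$$
for every $\sigma$, contrary to (ii). Hence $K=\Q$. Now \eqref{eq:contain} gives $L\subset V_\C$, and so $\dim V\ge\dim L\ge\dim W$. This proves the claim.

It follows that $V=\gamma W$ and $\cN=\gamma\cN_W$. Thus $\cN_W$ is a sheet of $\M_X$ passing through $X$. By Lemma \ref{lemma:one} (One sheet), $\cN_W=\cN$ and $W=V$. By Proposition \ref{prop:upper}, the list returned is the finite presentation of $\M_X$.
\end{proof}

\end{document}
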